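\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Ax}{\operatorname{Ax}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Definable sets in small cancellation quotients]{Definable sets in small cancellation quotients\\ of a hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the definable sets in a small cancellation quotient of a torsion-free non-elementary hyperbolic group $G$ in terms of the definable sets in $G$. In particular, a first-order sentence true in $G$ is true in every quotient whose relators have sufficiently short pieces. As a corollary we construct finitely generated infinite simple groups $H$ that are stable, have only cyclic proper subgroups, and are elementary subgroups of $H*\Z$. Thus acylindrical hyperbolicity is not preserved by elementary equivalence of finitely generated groups. This answers a question of Osin.
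\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $G$ is a torsion-free non-elementary hyperbolic group with a finite generating set $A$, and $L_A$ is the language of groups with the elements of $A$ as constants. Every quotient of $G$ is an $L_A$-structure. Kharlampovich and Myasnikov \cite{KM} described the sets definable in $G$ in terms of pieces, that is, repeated subwords, and so solved Malcev's problem on definable subgroups (see also \cite{PPST}). Roughly speaking, they showed that a formula cannot distinguish between long elements all of whose pieces are short. We prove that a formula also cannot tell whether such elements have been made trivial.

For $1\ne r\in G$ let $\ell_r=\lim |r^n|/n$. Let $\Ax(r)$ be the union of the bi-infinite geodesics in the Cayley graph that join the two fixed points of $r$ at infinity. We call a finite set $R$ of non-trivial elements \emph{$\epsilon$-small} if there is a number $\xi$, with $1\le\xi\le\epsilon\min_{r\in R}\ell_r$, such that for $r,r'\in R$ and $g\in G$ the nearest point projection of $g\Ax(r')$ to $\Ax(r)$ has diameter at most $\xi$, unless $r=r'$ and $g\in\langle r\rangle$. This is the usual metric small cancellation condition for long relators that are not proper powers.

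Our main result (Theorem \ref{main}) describes the definable sets in $G/\ncl R$. For sentences it gives the following.

\begin{theorem}\label{sentences}
For every sentence $\phi$ of $L_A$ there is $\epsilon>0$ such that, for every $\epsilon$-small set $R$,
$$G/\ncl R\models\phi\quad\Longleftrightarrow\quad G\models\phi .$$
\end{theorem}

The quotients are again torsion-free and hyperbolic, so the theorem can be iterated. This gives control of the full elementary theory of direct limits.

\begin{theorem}\label{monster}
Let $\phi$ be a sentence of $L_A$ true in $G$. There are continuum many pairwise non-isomorphic infinite torsion-free quotients $H$ of $G$ that satisfy $\phi$ and have the following properties:
\begin{enumerate}
\item $H$ is simple, and all its proper subgroups are cyclic;
\item the theory of $H$ is stable;
\item $H$ is an elementary subgroup of $H*\Z$.
\end{enumerate}
\end{theorem}

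The group $H*\Z$ is acylindrically hyperbolic. The group $H$ is not, because it has no non-abelian free subgroups \cite{Osin}. If $G$ has Kazhdan's property (T), then so does $H$, while $H*\Z$ does not. We obtain the following corollary.

\begin{corollary}\label{osin}
None of the following properties is preserved by elementary equivalence of finitely generated groups: acylindrical hyperbolicity, property (T), simplicity, containing a non-abelian free subgroup.
\end{corollary}

These results address two questions.

1) (Osin, see \cite{AF}) Is acylindrical hyperbolicity preserved by elementary equivalence among finitely generated groups?

2) (Knight's conjecture, over an arbitrary $G$; see \cite{CFH}) Does a sentence true in $G$ hold in a random quotient of $G$ with probability tending to one?

Hyperbolicity itself is preserved, by Sela \cite{Sela7} and Andr\'e \cite{Andre}. Corollary \ref{osin} gives a negative answer to the first question. Theorem \ref{sentences} gives a positive answer to the second in any model in which the relators are, for each $\epsilon$, $\epsilon$-small with probability tending to one, such as the few-relator model. For quotients of free groups Knight's conjecture has been treated by Kharlampovich and Sklinos \cite{KS} and in their later work with Myasnikov, and we claim no priority in that case.

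The closest earlier work is by Coulon, Fournier-Facio and Ho \cite{CFH}. They lift solutions of equations from small cancellation quotients of $G$, answer the second question for sentences with one block of quantifiers, and construct simple Tarski monsters $H$ for which the inclusion in $H*\Z$ is $\exists\forall\exists$-elementary. The plan of controlling the theory along a direct limit and comparing $H$ with $H*\Z$ is theirs. What is new here is the passage to arbitrary formulas.

The proof has two parts. In Section \ref{sec:sela} we collect the results we need from the work of Sela and of Kharlampovich and Myasnikov. In Section \ref{sec:closed} we deduce that a subgroup of an ultrapower of $G$ is elementary if it is closed under roots and algebraic solutions. In Section \ref{sec:lift} we construct many sections $G/\ncl R\to G$ such that each product is respected by all but boundedly many of them. They play the role of the canonical representatives of Rips and Sela \cite{RS}. In Section \ref{sec:main} we show that all but boundedly many of these sections create no new algebraic solutions, and we prove the main theorem. Theorem \ref{monster} is proved in Section \ref{sec:monster}.

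\section{Algebraic solutions and generic points}\label{sec:sela}

Limit groups are $G$-limit groups containing $G$. A \emph{specialization} is a homomorphism to $G$ that is the identity on $G$. The group $G$ is equationally Noetherian \cite{Sela7}. Hence there are countably many limit groups, and the specializations of each are the solutions of a finite system of equations. Some of the results below were first written for free groups. Their extension to $G$ is in \cite[Sections 1--3]{Sela7} and \cite[Section 1]{Sela9}.

\begin{theorem}\label{basic}
1) \cite[Section 6]{KM}, \cite{Sela7} Every formula is equivalent in $G$ to a Boolean combination of conjunctive $\exists\forall$-formulas
\begin{equation}\label{conj}
\exists X\,\bigl(U(P,X)=1\wedge\neg\exists Y\ V(P,X,Y)=1\bigr),
\end{equation}
where $U=1$ and $V=1$ are finite systems of equations.

2) \cite[Theorem 5.2]{Sela8} The theory of $G$ is stable.

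3) \cite[Section 7]{Sela7} $G$ is an elementary subgroup of $G*F$ for every free group $F$ of finite rank.
\end{theorem}

Let $B$ be a limit group generated over $G$ by tuples $P,X$, which is rigid or solid with respect to the parameters $P$. Following \cite{KM}, we call its rigid or strictly solid specializations \emph{algebraic solutions}. A \emph{family} over $p$ is a single rigid specialization, or a strictly solid family, in which $P$ has the value $p$.

\begin{theorem}[{\cite[Definition 1.5, Theorems 1.2, 1.7, 2.5, 2.9]{Sela3}, \cite[Section 3]{Sela7}}]\label{families}
For each such $B$ there are a finite system $U(P,X)=1$, positive existential formulas $D(P,X)$ and $E(P,X,X')$, and a number $N$, with the following properties.

1) A pair $(p,h)$ is an algebraic solution if and only if $U(p,h)=1$ and $\neg D(p,h)$. Its family then consists of the pairs $(p,h')$ with $E(p,h,h')$.

2) There are at most $N$ families over any $p$.

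3) Every family over $p$ contains a pair $(p,h)$ such that each geodesic $[1,h_i]$ lies in the $N$-neighborhood of a union of at most $N$ translates of the geodesics $[1,p_l]$ and of edges of the Cayley graph.
\end{theorem}

We call a solution as in 3) \emph{short}. Each coordinate of a short solution is a product of boundedly many generators, vertices of the geodesics $[1,p_l]$, and their inverses.

A \emph{graded completion} $T$ is built from a rigid or solid group $B$ by adding free, abelian and surface floors, and it retracts onto $B$ \cite{Sela2}. The \emph{fiber} of $T$ over a family is the set of specializations of $T$ that restrict to members of that family. If $B$ is solid, its modular structure is counted as the lowest floor. As usual, we pass to the strata of the singular locus, so that the fibers under consideration are non-degenerate.

By a \emph{point} of a fiber we mean a specialization that factors through the corresponding resolution. That is, it is obtained from the family by the retractions and modular automorphisms of the floors and by assigning values to the free floors. A point comes with a vector of integer \emph{exponents}, which record the powers assigned to the generators of the abelian floors.

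A \emph{test sequence} in a fiber is a sequence of points whose $k$-th term satisfies a list of conditions depending on $k$ \cite[Definition 1.20]{Sela2}. We call a point \emph{$k$-generic} if it satisfies these conditions for some index $\ge k$. In a \emph{graded test sequence} the $k$-th term is $k$-generic, and the fiber may vary with $k$.

\begin{theorem}[{Diophantine envelope, \cite[Theorem 1.5]{Sela9}}]\label{envelope}
For every formula $\phi(P,Y)$ there are finitely many graded completions with parameters $P$, each containing a tuple $Y$, with the following property. If $G\models\phi(p,y)$, then $(p,y)$ extends to a specialization in a fiber of one of them, and this fiber contains a test sequence all of whose terms satisfy $\phi$.
\end{theorem}

An \emph{operation} on a list of elements of $G$ appends to it a generator, the inverse of an entry, the product of two entries, or an arbitrary element of the centralizer of a non-trivial entry.

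\begin{theorem}[{\cite[Sections 1 and 3]{Sela2}, \cite[Section 2]{Sela7}}]\label{test}
Let $T$ be a graded completion generated by a tuple $Z$.

1) An equation over $G$ that holds for infinitely many terms of a test sequence in a fiber holds on the whole fiber.

2) For every $k$ there is a number $n(k)$ such that, in any fiber, a $k$-generic point can be obtained from any member of the family by at most $n(k)$ operations. The exponents of this point can be prescribed modulo any given integer.

3) For every system $U(Z,X)=1$ there are finitely many graded completions $T'$ with the following properties. Each consists of a graded closure of $T$ and further floors, and contains a tuple $X$ with $U(Z,X)=1$. If $(t_n)$ is a graded test sequence of $T$ and $U(t_n,x_n)=1$, then infinitely many of the pairs $(t_n,x_n)$ extend to points of one $T'$.
\end{theorem}

Part 2) records the form of Sela's construction of test sequences. Part 3) is the construction of graded formal Makanin--Razborov diagrams. We give more details on both in the Appendix.

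Call two sequences of points \emph{parallel} if their $n$-th terms lie in the same fiber and, for every $M$, have exponents congruent modulo $M$ when $n$ is large. A fiber of a graded closure of $T$ is obtained from a fiber of $T$ by passing to overgroups of bounded finite index in the abelian floors. Extending to it is a congruence condition on the exponents. Thus the completions $T'$ in 3) have the following property.

\begin{itemize}
\item[$(*)$] Suppose that points $t_n$ of $T$ extend to points $s_n$ of $T'$, and that $(t'_n)$ is parallel to $(t_n)$. Then, after passing to a subsequence, $(t'_n)$ extends to a sequence $(s'_n)$ parallel to $(s_n)$. If $(t'_n)$ is a graded test sequence, then a generic choice on the added floors makes $(s'_n)$ a graded test sequence.
\end{itemize}

The next lemma is implicit in Sela's use of graded closures. What matters is that $k$ and $M$ do not depend on the fiber.

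\begin{lemma}\label{uniform}
For every graded completion $T$ and every formula $\phi(Z)$ there are $k$ and $M$ such that $\phi$ has the same truth value at any two $k$-generic points that lie in the same fiber and have exponents congruent modulo $M$.
\end{lemma}

\begin{proof}
The statement passes to Boolean combinations, so we may assume that $\phi$ has the form (\ref{conj}). If it fails, there are parallel graded test sequences $(t_n)$ and $(t'_n)$ with $\phi(t_n)$ true and $\phi(t'_n)$ false. Let $x_n$ be a value of $X$ that witnesses $\phi(t_n)$. We pass to subsequences freely.

By Theorem \ref{test}.3, the pairs $(t_n,x_n)$ extend to points $s_n$ of some $T'$. By $(*)$, the sequence $(t'_n)$ extends to a graded test sequence $(s'_n)$ of $T'$ parallel to $(s_n)$. Its $X$-coordinates satisfy $U(t'_n,x'_n)=1$. Since $\phi(t'_n)$ is false, the system $V(t'_n,x'_n,Y)=1$ has a solution.

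Now apply Theorem \ref{test}.3 to $T'$ and $V$. The points $s'_n$ extend to a completion $T''$ in which $V=1$ has a solution. By $(*)$, so do the points $s_n$. Hence $V(t_n,x_n,Y)=1$ has a solution, contrary to the choice of $x_n$.
\end{proof}

\section{Closed subgroups}\label{sec:closed}

Let $G^*$ be the ultrapower of $G$ over a non-principal ultrafilter on $\mathbb N$. If $1\ne g=(g_n)\in G^*$, then the centralizer of $g_n$ is infinite cyclic for almost all $n$. A sequence of generators of these centralizers defines an element of $G^*$, unique up to inversion, which we call the \emph{root} of $g$. Algebraic solutions and families in $G^*$ are defined by the formulas of Theorem \ref{families}.

\begin{definition}
A subgroup $\Gamma$ with $G\le\Gamma\le G^*$ is \emph{closed} if it contains the roots of its non-trivial elements and if, for every rigid or solid $B$ and every tuple $p$ in $\Gamma$, each family over $p$ has a member with coordinates in $\Gamma$.
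\end{definition}

\begin{theorem}\label{closed}
A closed subgroup of $G^*$ is an elementary subgroup.
\end{theorem}

\begin{proof}
Let $S$ be a non-empty set defined in $G^*$ by $\phi(p,Y)$, where $p=(p_n)$ is a tuple in $\Gamma$. Let $S_n$ be the set defined in $G$ by $\phi(p_n,Y)$. By the Tarski--Vaught test it is enough to find an element of $S$ with coordinates in $\Gamma$.

\smallskip
\emph{Step 1. If almost all $S_n$ are finite, then $S$ is finite and all its elements have coordinates in $\Gamma$.}

Let $y\in S_n$, and take the fiber and the test sequence given by Theorem \ref{envelope}. The tuple $Y$ has the same value at infinitely many terms of the sequence. By Theorem \ref{test}.1 it is constant on the fiber. Therefore $y=w(p_n,h)$, where $w$ is the image of $Y$ under the retraction $T\to B$, and $(p_n,h)$ is any member of the family. There are finitely many completions and boundedly many families. So $S$ is finite. Each family over $p$ has a member in $\Gamma$, and the claim follows.

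\smallskip
\emph{Step 2. If $S$ lies in the centralizer $C$ of a non-trivial element of $\Gamma$, then $S$ meets $\Gamma$.}

Let $c=(c_n)\in\Gamma$ be the root of this element, and add $c$ to the parameters. By Step 1 we may assume that the sets $S_n\subseteq\langle c_n\rangle$ are infinite. Apply Lemma \ref{uniform} to the completion obtained from the limit group $\langle G,p\rangle$ by one abelian floor over the centralizer of $c$, and do the same with $c^{-1}$ in place of $c$. We get $M$, independent of $n$, such that the set $\{i: c_n^i\in S_n\}$ is $M$-periodic near $+\infty$ and near $-\infty$.

Its behavior on a residue class $a+M\Z$ is the same at both ends. Otherwise the formula $c_n^axy^{-1}\in S_n$ would order an infinite sequence of powers of $c_n$, contrary to stability. So there is $a$ such that, for almost all $n$, the set $c_n^a\langle c_n^M\rangle\setminus S_n$ is finite. By Step 1 the definable set $c^aC^M\setminus S$ is finite. Hence $S$ contains $c^{a+Mi}$ for some integer $i$.

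\smallskip
\emph{Step 3. The general case.}

By Theorem \ref{envelope} there is one completion $T$ such that, for almost all $n$, some fiber of $T$ over $p_n$ contains a test sequence satisfying $\phi$. The corresponding families define a family over $p$ in $G^*$. Choose a member $(p,h)$ of it in $\Gamma$.

Let $k$ and $M$ be given by Lemma \ref{uniform}. By Theorem \ref{test}.2, a bounded number of operations applied to $(p_n,h_n)$ produces a $k$-generic point whose exponents are congruent modulo $M$ to those of the $k$-th term of the test sequence. This point satisfies $\phi$. For almost all $n$ the operations follow the same pattern. So there are words $w,w_1,\dots,w_s$ with coefficients in $G$, and elements $\tau_1,\dots,\tau_s$ of $G^*$, such that
\begin{equation}\label{program}
\begin{gathered}
w_i(p,h,\tau_1,\dots,\tau_{i-1})\ne1,\qquad [\tau_i,\,w_i(p,h,\tau_1,\dots,\tau_{i-1})]=1\qquad(1\le i\le s),\\
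w(p,h,\tau_1,\dots,\tau_s)\in S .
\end{gathered}
\end{equation}

The set of all $\tau_1$ that extend to a solution of (\ref{program}) is non-empty and definable over $\Gamma$. It lies in the centralizer of $w_1(p,h)\in\Gamma$. By Step 2 we can choose $\tau_1\in\Gamma$. In the same way we then choose $\tau_2,\dots,\tau_s\in\Gamma$ one after another. This gives an element of $S$ with coordinates in $\Gamma$.
\end{proof}

\section{Sections of a small cancellation quotient}\label{sec:lift}

In this section $R$ is an $\epsilon$-small set, $\xi$ is the number from the definition, and $g\mapsto\bar g$ is the projection to $\bar G=G/\ncl R$. We assume that $\epsilon$ is sufficiently small in terms of $G$ and $A$.

An \emph{axis} is a translate $Y=g\Ax(r)$ with $r\in R$. For each axis we fix one such $g=g_Y$, and we put $\ell_Y=\ell_r$ and $r_Y=grg^{-1}$. The stabilizer of $Y$ is $\langle r_Y\rangle$. An \emph{object} is an axis or an element of $G$.

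\begin{lemma}\label{coord}
There is a constant $C$, depending only on $G$ and $A$, with the following property. Put $\Theta=C\xi$. For every axis $Y=g_Y\Ax(r)$ and every object $X\ne Y$ there is a real number $\pi_Y(X)$ such that, with $d_Y(X,X')=|\pi_Y(X)-\pi_Y(X')|$, the following hold.
\begin{itemize}
\item[(a)] $\pi_Y(X)=\pi_{\Ax(r)}(g_Y^{-1}X)$ and $\pi_Y(r_YX)=\pi_Y(X)+\ell_Y$.
\item[(b)] For $u,v\in G$ only finitely many axes satisfy $d_Y(u,v)>\Theta$.
\item[(c)] If $Y\ne Z$ are axes, $X\neq Y,Z$ is an object, and $d_Y(X,Z)>\Theta$, then $\pi_Z(X)=\pi_Z(Y)$.
\item[(d)] $d_Y(1,a)\le\Theta$ for $a\in A$, and $d_Z(v,Y)\le\Theta$ for every vertex $v$ of $Y$. Every real number is within $\Theta$ of $\pi_Y(v)$ for some vertex $v$ of $Y$.
\item[(e)] If $v$ lies on a geodesic $[u,w]$, then $\pi_Y(v)$ is within $\Theta$ of the interval between $\pi_Y(u)$ and $\pi_Y(w)$.
\item[(f)] The difference $d(u,v)-\bigl(d(u,Y)+d_Y(u,v)+d(Y,v)\bigr)$ is at most $\Theta$. If $d_Y(u,v)>2\Theta$, it is at least $-\Theta$.
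\end{itemize}
\end{lemma}

\begin{proof}
Regard the elements of $G$ as one-point spaces. Nearest point projections between objects satisfy the projection axioms of Bestvina, Bromberg and Fujiwara \cite{BBF} with a constant $O(\xi)$. By Bestvina, Bromberg, Fujiwara and Sisto \cite[Theorem 4.1]{BBFS}, they can be changed equivariantly by $O(\xi)$ so that the following stronger axiom holds: if the projections of $X$ and $Z$ to $Y$ are farther apart than a fixed multiple of $\xi$, then the projections of $X$ and $Y$ to $Z$ are \emph{equal}.

The set $\Ax(r)$ is within bounded distance of a geodesic line, along which $r^n$ acts as the shift by $n\ell_r$ up to a bounded error. The group $\langle r\rangle$ acts freely on the collection of modified projections to $\Ax(r)$. Assign to one projection in each orbit its position on the line, and extend by (a), taking $g_{\Ax(r)}=1$. Then $\pi_Y(X)$ depends only on the modified projection of $X$ to $Y$, which gives (b) and (c). It differs by $O(\xi)$ from the position of the nearest point projection. So (d)--(f) follow, for large $C$, from the standard properties of projections to a geodesic in a hyperbolic space.
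\end{proof}

We assume from now on that $\Theta\le\ell_r/1000$ for all $r\in R$. We need the following results of small cancellation theory.

\begin{theorem}[\cite{Olsh}, \cite{Delzant}]\label{sc}
1) For sufficiently small $\epsilon$, the group $\bar G$ is torsion-free and hyperbolic. If $u\ne v$ and $\bar u=\bar v$, then $d_Y(u,v)\ge 2\ell_Y/3$ for some axis $Y$ (Greendlinger's lemma).

2) If $K\le G$ is non-abelian, $g\in G$ and $\epsilon>0$, then $\{g^{-1}w\}$ is $\epsilon$-small for some $w\in K$.
\end{theorem}

For $u,v\in G$ let $S(u,v)$ be the finite set of axes with $d_Y(u,v)>2\Theta$. The next lemma is a form of the tripod property in \cite{BBFS}.

\begin{lemma}\label{order}
1) The set $S(u,v)$ is linearly ordered by
$$Y<Z\ \Longleftrightarrow\ \pi_Z(Y)=\pi_Z(u)\ \Longleftrightarrow\ \pi_Y(Z)=\pi_Y(v).$$

2) The predecessors of $Y\in S(u,v)$ are the axes $Z\ne Y$ with $d_Z(u,Y)>2\Theta$. Its successors are the axes $Z\neq Y$ with $d_Z(Y,v)>2\Theta$.

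3) Let $w\in G$. If $Y<Z$ in $S(u,v)$ and $d_Z(u,w)>\Theta$, then $\pi_Y(w)=\pi_Y(v)$. The numbers $\pi_Y(u),\pi_Y(v),\pi_Y(w)$ are pairwise distinct for at most two $Y\in S(u,v)$.
\end{lemma}

\begin{proof}
1) Let $Y\ne Z$ belong to $S(u,v)$. Either $d_Y(u,Z)>\Theta$ or $d_Y(Z,v)>\Theta$. In the first case (c) gives $\pi_Z(Y)=\pi_Z(u)$. Then $d_Z(Y,v)>\Theta$, and so $\pi_Y(Z)=\pi_Y(v)$. The second case gives the same equalities with $u$ and $v$ interchanged. If $X<Y<Z$, then $d_Y(X,Z)=d_Y(u,v)$, so $\pi_Z(X)=\pi_Z(Y)=\pi_Z(u)$ and $X<Z$.

2) If $Z<Y$, then $d_Z(u,Y)=d_Z(u,v)$. Conversely, if $d_Z(u,Y)>2\Theta$, then $\pi_Y(Z)=\pi_Y(u)$. So $d_Y(Z,v)>\Theta$ and $\pi_Z(v)=\pi_Z(Y)$. The statement on successors is symmetric.

3) We have $d_Z(Y,w)=d_Z(u,w)>\Theta$, so $\pi_Y(w)=\pi_Y(Z)=\pi_Y(v)$. Now let $X<Y<Z$. Either $d_Y(u,w)>\Theta$ or $d_Y(w,v)>\Theta$. In the first case $\pi_X(w)=\pi_X(v)$. In the second, by symmetry, $\pi_Z(w)=\pi_Z(u)$.
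\end{proof}

By 1) and 2), the ordered list of predecessors $Z$ of $Y$, together with the pairs $(\pi_Z(u),\pi_Z(v))$, depends only on $u$ and $Y$. The same data for the successors depend only on $Y$ and $v$.

We now insert new letters into the elements of $G$ at marked places of the relators. This is a non-commutative version of the counting quasimorphisms of Brooks; compare \cite{HS}. Put
$$m=\bigl\lfloor \min\nolimits_r\ell_r/(5\Theta)\bigr\rfloor .$$
Thus $m\to\infty$ as $\epsilon\to0$. For $r\in R$ choose $0<\theta_{r,1}<\dots<\theta_{r,m}<\ell_r$. The numbers $\theta_{r,j}+n\ell_r$, $n\in\Z$, are the \emph{marks of index $j$}. We choose them so that distinct marks are more than $4\Theta$ apart and no mark is a value of $\pi_{\Ax(r)}$.

Let $\widehat G$ be the free product of $G$ with the free group on letters $e_{r,j}$, where $r\in R$ and $1\le j\le m$. For a set $J$ of indices, an equality \emph{modulo $J$} is one that holds after killing all $e_{r,j}$ with $j\in J$.

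Label the mark $\theta_{r,j}+n\ell_r$ by $r^ne_{r,j}r^{-n}$. For real numbers $a\le b$ that are not marks, let $\mu_r(a,b)$ be the product of the labels of the marks between them, in increasing order. Put $\mu_r(b,a)=\mu_r(a,b)^{-1}$. Then
\begin{equation}\label{mu}
\mu_r(a,b)\mu_r(b,b')=\mu_r(a,b'),\qquad \mu_r(a+\ell_r,b+\ell_r)=r\mu_r(a,b)r^{-1}.
\end{equation}
For $Y=g_Y\Ax(r)$ and $u,v,g\in G$ define
$$\mu_Y(u,v)=g_Y\,\mu_r\bigl(\pi_Y(u),\pi_Y(v)\bigr)\,g_Y^{-1},\qquad
\sigma(u,v)=\prod_{Y\in S(u,v)}\mu_Y(u,v),\qquad c(g)=\sigma(1,g)\,g,$$
where the product is taken in the order of Lemma \ref{order}.

By (\ref{mu}), $\mu_Y$ does not depend on the choice of $g_Y$. Hence $\sigma(gu,gv)=g\sigma(u,v)g^{-1}$. Also $\sigma(v,u)=\sigma(u,v)^{-1}$. The map $c:G\to\widehat G$ commutes with inversion, and it fixes $1$ and the generators. Killing all the new letters sends $c(g)$ to $g$.

\begin{lemma}\label{triangle}
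For $x,y\in G$ there is a set $J$ of at most $18$ indices such that $c(xy)=c(x)c(y)$ modulo $J$.
\end{lemma}

\begin{proof}
Put $u=1$, $v=x$, $w=xy$. We have to show that $\sigma(u,v)\sigma(v,w)\sigma(w,u)=1$ modulo $J$. Consider only the axes in $S(u,v)\cup S(v,w)\cup S(w,u)$. By Lemma \ref{order}.3, the coordinates of $u,v,w$ are pairwise distinct on at most six of them. Let $J$ consist of the indices of the marks that lie within $2\Theta$ of one of these coordinates on one of these axes. Then $|J|\le18$. We work modulo $J$.

If $d_Y(v,w)\le2\Theta$, then $\mu_Y(v,w)=1$. Indeed, either the two coordinates are equal or all marks between them have been killed. The same holds for the other two pairs. So each axis that gives a non-trivial factor is of exactly one of the following types.

It is of \emph{type $u$} if $d_Y(v,w)\le2\Theta$. Then $\mu_Y(u,v)=\mu_Y(u,w)\ne1$, and $Y$ lies in both $S(u,v)$ and $S(u,w)$. Types $v$ and $w$ are defined in the same way. It is \emph{central} if it lies in all three sets.

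By Lemma \ref{order}.3, an axis that precedes a central axis or an axis of type $u$ in $S(u,v)$ satisfies $\pi_Y(v)=\pi_Y(w)$. Hence there is at most one central axis $Y_0$. Moreover, in $S(u,v)$ the axes of type $u$ come first, then $Y_0$, and then the axes of type $v$. By Lemma \ref{order}.1 the axes of type $u$ have the same order in $S(u,v)$ and in $S(u,w)$. Let $\alpha_u$ be the product of their factors, and define $\alpha_v$ and $\alpha_w$ similarly. Then
$$\sigma(u,v)=\alpha_u\,\mu_{Y_0}(u,v)\,\alpha_v^{-1},$$
where the middle factor is omitted if there is no central axis. The same holds for the other two sides. By (\ref{mu}) the product of the three is trivial.
\end{proof}

Next we pass to the quotient. Put
$$\widetilde G=\widehat G/\ncl{\,e_{r,1}\cdots e_{r,m}\,r : r\in R\,}.$$
In $\widetilde G$ we have $\mu_r(0,\ell_r)=r^{-1}$. By (\ref{mu}) it follows that
\begin{equation}\label{turn}
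\mu_r(a,a\pm\ell_r)=r^{\mp1}\quad\text{in $\widetilde G$, for all $a$}.
\end{equation}
Call a pair $(u,v)$ \emph{taut} if $d_Y(u,v)<\ell_Y-2\Theta$ for all axes $Y$. Call $g\in G$ taut if $(1,g)$ is taut.

\begin{lemma}\label{taut}
1) Every element of $\bar G$ has a taut preimage. The image of $c(g)$ in $\widetilde G$ is the same for all its taut preimages $g$.

2) For every index $j$, every element of $\bar G$ has a taut preimage $g$ such that $c(g)$ contains no letter of index $j$.

3) Any two elements of $\bar G$ have preimages $x,y$ such that $x$, $y$ and $xy$ are taut.

4) If $g$ is taut, then every vertex of a geodesic $[1,g]$ is a product of at most three taut elements.
\end{lemma}

\begin{proof}
Let $g$ be taut and $Y\in S(1,g)$. Choose $\rho=r_Y^{\pm1}$ so that $\rho$ moves $\pi_Y(g)$ in the direction of $\pi_Y(1)$. We call $\rho g$ the \emph{flip} of $g$ at $Y$. The number $d_Y(1,\rho g)=\ell_Y-d_Y(1,g)$ again lies strictly between $2\Theta$ and $\ell_Y-2\Theta$. By Lemma \ref{order}, the predecessors of $Y$ and their coordinates do not change, and its successors are translated by $\rho$. So $\rho g$ is taut. Write $\sigma(1,g)=\alpha\,\mu_Y(1,g)\,\beta$, where $\alpha$ and $\beta$ come from the predecessors and the successors. By (\ref{turn}), in $\widetilde G$ we have
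$$c(\rho g)=\alpha\,\mu_Y(1,g)\rho^{-1}\cdot\rho\beta\rho^{-1}\cdot\rho g=c(g).$$

1) Suppose that $d_Y(u,v)\ge3\ell_Y/5$. Moving $v$ in the direction of $u$ by $r_Y^{\pm1}$ decreases $d_Y(u,v)$ by at least $\ell_Y/5$. By (f) it decreases $d(u,v)$. Hence a shortest preimage $g_0$ satisfies $d_Y(1,g_0)<3\ell_Y/5$ for all $Y$, and it is taut.

Let $g\ne g_0$ be another taut preimage. By Theorem \ref{sc} there is $Y$ with $d_Y(g_0,g)\ge2\ell_Y/3$. Then $\pi_Y(g)-\pi_Y(1)$ has the same sign as $\pi_Y(g)-\pi_Y(g_0)$, and its absolute value exceeds $\ell_Y/15$. So the flip of $g$ at $Y$ is defined and is closer to $g_0$. By induction, $g$ is joined to $g_0$ by flips.

2) The intervals traversed on $Y$ before and after a flip at $Y$ together cover exactly one period. So exactly one of them contains a mark of index $j$. A flip does not change the indices of the marks crossed on the other axes of the list. We can therefore remove the crossings of index $j$ one at a time.

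3) Lift the vertices $1,\bar x,\bar x\bar y$ to a triple $u,v,w\in G$ of least perimeter. It is enough to show that all three pairs are taut, since we may then translate so that $u=1$. Suppose not. After renaming the vertices and, if necessary, reversing the direction of $Y$, we have
$$\pi_Y(u)\le\pi_Y(v)\le\pi_Y(w),\qquad d_Y(u,w)\ge\ell_Y-2\Theta,\qquad d_Y(v,w)\ge\ell_Y/2-\Theta .$$
Move $w$ back by one period. Then $d_Y(u,w)$ decreases by at least $\ell_Y-4\Theta$, and $d_Y(v,w)$ increases by at most $2\Theta$. By (f) the perimeter decreases, a contradiction.

4) Let $v\in[1,g]$. By (e), $d_Y(1,v)<\ell_Y$ for all $Y$. If $d_Y(1,v)\ge\ell_Y-2\Theta$, then the coordinates of $1,v,g$ on $Y$ are pairwise distinct, by (e) and the tautness of $g$. So there are at most two such axes. On one of them choose a vertex $v'$ whose coordinate is within $\Theta$ of the midpoint of $\pi_Y(1)$ and $\pi_Y(v)$. By (d) and Lemma \ref{order}, the set $S(1,v')$ consists of $Y$ and its predecessors, and $S(v',v)$ consists of $Y$ and its successors. The coordinates on the axes other than $Y$ are unchanged, and $Y$ no longer violates tautness. Repeat this for the second axis.
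\end{proof}

Define $\Lambda:\bar G\to\widetilde G$ by letting $\Lambda(\bar g)$ be the image of $c(g)$, where $g$ is a taut preimage. Let $\rho_j:\widetilde G\to G$ be the retraction that sends $e_{r,j}$ to $r^{-1}$ and kills the letters of all other indices. Put
$$\lambda_j=\rho_j\circ\Lambda:\bar G\to G\qquad(1\le j\le m).$$

\begin{proposition}\label{sections}
Each $\lambda_j$ is a section of the projection $G\to\bar G$, and $\lambda_j(\bar a)=a$ for $a\in A^{\pm1}$. The element $\lambda_j(\bar g)$ is taut, and $c(\lambda_j(\bar g))$ contains no letter of index $j$. For $\bar x,\bar y\in\bar G$ there is a set $J$ of at most $18$ indices such that $\Lambda(\bar x\bar y)=\Lambda(\bar x)\Lambda(\bar y)$ modulo $J$. In particular,
$$\lambda_j(\bar x\bar y)=\lambda_j(\bar x)\lambda_j(\bar y)\quad\text{for all } j\notin J .$$
\end{proposition}

\begin{proof}
If $g$ is the preimage given by Lemma \ref{taut}.2, then $\lambda_j(\bar g)=\rho_j(c(g))=g$. The generators are taut and are fixed by $c$. The statement on products follows from Lemma \ref{taut}.3 and Lemma \ref{triangle}.
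\end{proof}

\begin{corollary}\label{centralizers}
Let $g\in G$ generate its own centralizer. If $\epsilon$ is small enough, then $\bar g$ generates its own centralizer in $\bar G$.
\end{corollary}

\begin{proof}
Let $\bar x$ commute with $\bar g$. If $m>18(|g|+2)$, there is $j$ such that $\lambda_j(\bar g)=g$ and $\lambda_j(\bar x)$ commutes with $g$. Then $\lambda_j(\bar x)\in\langle g\rangle$.
\end{proof}

\section{Main Theorem}\label{sec:main}

We apply the maps $c$, $\Lambda$ and $\lambda_j$ to tuples coordinatewise.

\begin{theorem}\label{main}
For every formula $\phi(P)$ of $L_A$ there are $\epsilon>0$ and $k$ with the following property. If $R$ is $\epsilon$-small and $\bar p$ is a tuple in $\bar G=G/\ncl R$, then
$$\bar G\models\phi(\bar p)\quad\Longleftrightarrow\quad G\models\phi(\lambda_j(\bar p))$$
for all but at most $k$ of the indices $j=1,\dots,m$.
\end{theorem}

Since $m\to\infty$ as $\epsilon\to0$, Theorem \ref{sentences} is a special case. For small $\epsilon$, the set defined by $\phi$ in $\bar G$ consists of the tuples most of whose lifts lie in the set defined by $\phi$ in $G$.

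The difficulty is that a lift $\lambda_j(\bar p)$ may have algebraic solutions that degenerate in the quotient. The next lemma shows that this happens for boundedly many $j$. The idea is to lift solutions that belong to different indices to one group $G*F$, where the number of families is bounded.

\begin{lemma}\label{nonew}
For every rigid or solid group $B$ there is a number $k$, independent of $R$, with the following property. For every tuple $\bar p$ in $\bar G$ there are a set $J$ of at most $k$ indices and a set $\mathcal H$ of at most $k$ tuples in $\bar G$ such that, for $j\notin J$, every family over $\lambda_j(\bar p)$ contains $(\lambda_j(\bar p),\lambda_j(\bar h))$ for some $\bar h\in\mathcal H$.
\end{lemma}

\begin{proof}
Let $U,D,E,N$ be as in Theorem \ref{families}, and write $p_j=\lambda_j(\bar p)$. We first show that there is $b$, depending only on $B$, such that every short algebraic solution $(p_j,h)$ has a set $J(j,h)$ of at most $b$ indices, containing $j$, for which
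\begin{align}
U(c(p_j),c(h))&=1\quad\text{in $\widehat G$ modulo $J(j,h)$},\label{first}\\
c(h)&=\Lambda(\bar h)\quad\text{in $\widetilde G$ modulo $J(j,h)$}.\label{second}
\end{align}
Equality (\ref{first}) follows from $U(p_j,h)=1$ by boundedly many applications of Lemma \ref{triangle}. The coordinates of $p_j$ are taut. So, by Lemma \ref{taut}.4, each coordinate of $h$ is a product of boundedly many taut elements. The two sides of (\ref{second}) agree on taut elements, and both respect a given product modulo boundedly many indices. This gives (\ref{second}).

Now choose pairs $(j_1,h_1),(j_2,h_2),\dots$ for as long as possible, subject to the following conditions:
\begin{itemize}
\item[(i)] $(p_{j_t},h_t)$ is a short algebraic solution;
\item[(ii)] $j_t\notin J(j_i,h_i)$ for $i<t$;
\item[(iii)] $\neg E\bigl(p_{j_t},h_t,\lambda_{j_t}(\bar h_i)\bigr)$ for $i<t$.
\end{itemize}
If the process stops, then $J=\bigcup_i J(j_i,h_i)$ and $\mathcal H=\{\bar h_i\}$ have the required property, because every family has a short member. So it is enough to show that the process stops in fewer than $(b+1)(N+1)$ steps.

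Suppose that $(b+1)(N+1)$ pairs have been chosen. Keep the last pair $(j_t,h_t)$, discard the earlier pairs whose index lies in $J(j_t,h_t)$, and repeat with the remaining ones. At least $N+1$ pairs are kept. Number $N+1$ of them from $0$ to $N$ in their original order, and put $W=\{j_0,\dots,j_N\}$. Together with (ii), the choice gives
\begin{equation}\label{free}
W\cap J(j_i,h_i)=\{j_i\}\qquad(0\le i\le N).
\end{equation}

Let $G_W$ be the quotient of $\widetilde G$ obtained by killing all letters whose index is not in $W$. Each defining relation eliminates one of the remaining letters. So $G_W$ is the free product of $G$ and a free group of finite rank. The retractions $\rho_j$ with $j\in W$ factor through $G_W$.

Let $q$ be the image of $\Lambda(\bar p)$ in $G_W$. It is also the image of $c(p_j)$, for every $j$. Delete the letters of index $j_i$ from $c(h_i)\in\widehat G$, and let $z_i$ be the image of the result in $G_W$. This deletion is an endomorphism of $\widehat G$ that fixes $G$ and $c(p_{j_i})$. Therefore (\ref{first}) and (\ref{free}) give
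$$U(q,z_i)=1\quad\text{in } G_W .$$
We have $\rho_j(q)=p_j$ for $j\in W$, and $\rho_{j_i}(z_i)=h_i$. For $t\ne i$ the map $\rho_{j_t}$ kills all letters with index in $J(j_i,h_i)$. So by (\ref{second}),
$$\rho_{j_t}(z_i)=\rho_{j_t}(c(h_i))=\lambda_{j_t}(\bar h_i).$$

The formula $D$ is positive existential, and $D(p_{j_i},h_i)$ is false in $G$. Hence $D(q,z_i)$ is false in $G_W$. Thus the pairs $(q,z_0),\dots,(q,z_N)$ all satisfy $U=1\wedge\neg D$. The bound in Theorem \ref{families}.2 is a first-order statement, so by Theorem \ref{basic}.3 it holds in $G_W$. Hence $G_W\models E(q,z_t,z_i)$ for some $i<t$. The formula $E$ is positive existential too. Applying $\rho_{j_t}$ we get
$$G\models E\bigl(p_{j_t},h_t,\lambda_{j_t}(\bar h_i)\bigr),$$
which contradicts (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose the theorem fails for $\phi$. Then for every large $n$ there are a $(1/n)$-small set $R_n$ and a tuple $\bar p_n$ in $\bar G_n=G/\ncl{R_n}$ for which the equivalence fails on a set $I_n$ of more than $n$ indices.

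Take ultraproducts over a non-principal ultrafilter. We obtain an $L_A$-structure $\bar G^*$, a tuple $\bar p$ in it, and a set $I$ of indices. The set $I$ is uncountable, because $|I_n|\to\infty$. Each $j\in I$ defines a section $\lambda_j:\bar G^*\to G^*$ of the projection $G^*\to\bar G^*$, and
\begin{equation}\label{fail}
\bar G^*\models\phi(\bar p)\quad\Longleftrightarrow\quad G^*\models\neg\phi(\lambda_j(\bar p)).
\end{equation}
The bounds in Proposition \ref{sections} and Lemma \ref{nonew} are uniform. So both statements hold for $\bar G^*$, with finite sets $J$ and $\mathcal H$. The groups $\bar G_n$ are torsion-free and hyperbolic, so roots are defined in $\bar G^*$ as they are in $G^*$.

There are countably many groups $B$. By the L\"owenheim--Skolem theorem there is a countable elementary substructure $\bar\Gamma$ of $\bar G^*$ that contains $\bar p$, the roots of its non-trivial elements, and the tuples in the sets $\mathcal H$ given by Lemma \ref{nonew} for all $B$ and all tuples in $\bar\Gamma$. The sets $J$ given by Proposition \ref{sections} and Lemma \ref{nonew} for elements and tuples of $\bar\Gamma$ have countable union. Choose $j\in I$ outside this union.

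Then $\lambda_j$ is an $L_A$-isomorphism from $\bar\Gamma$ onto a subgroup $\Gamma$ of $G^*$ that contains $G$. We claim that $\Gamma$ is closed. By the choice of $j$, every family over a tuple in $\Gamma$ has a member in $\Gamma$. Let $1\neq\bar g\in\bar\Gamma$, and let $\bar z$ be its root. The element $\lambda_j(\bar z)$ commutes with $\lambda_j(\bar g)$. Almost all its components are not proper powers in $G$, since their images in $\bar G_n$ are not. So $\lambda_j(\bar z)$ is the root of $\lambda_j(\bar g)$, and the claim is proved.

By Theorem \ref{closed}, $\Gamma$ is an elementary subgroup of $G^*$. Therefore
$$\bar G^*\models\phi(\bar p)\iff\bar\Gamma\models\phi(\bar p)\iff\Gamma\models\phi(\lambda_j(\bar p))\iff G^*\models\phi(\lambda_j(\bar p)).$$
This contradicts (\ref{fail}).
\end{proof}

\section{Tarski monsters}\label{sec:monster}

In this section we prove Theorem \ref{monster}. We construct epimorphisms $G=G_0\to G_1\to\cdots$ of torsion-free non-elementary hyperbolic groups, together with increasing sequences of finite sets:
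\begin{itemize}
\item $\Phi_n$, consisting of $L_A$-sentences true in $G_n$;
\item $\Psi_n$, consisting of $L_{A\cup\{s\}}$-sentences true in $G_n*\langle s\rangle$;
\item $C_n$, consisting of words that generate their own centralizers in $G_n$.
\end{itemize}
The set $\Phi_0$ consists of $\phi$ and a sentence saying that two generators do not commute. The sets $\Psi_0$ and $C_0$ are empty.

Call $r\in G_n$ \emph{admissible} if $G_n/\ncl r$ is torsion-free and hyperbolic, and the three conditions above remain true when $G_n$ is replaced by this quotient. For sufficiently small $\epsilon$, every $r$ for which $\{r\}$ is $\epsilon$-small is admissible. This follows from Theorem \ref{sc}, Corollary \ref{centralizers}, and Theorem \ref{sentences} applied to $G_n$ and to $G_n*\langle s\rangle$. For the last group, note that an axis lying in another coset of $G_n$ projects to the Cayley graph of $G_n$ in a single vertex. So passing to the free product increases $\xi$ by at most a constant.

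We arrange the following countably many tasks in a sequence and perform one at each stage. The group changes only in tasks 4) and 5).

\smallskip
1) \emph{For a sentence $\psi$ of $L_A$.} Add to $\Phi_n$ whichever of $\psi$ and $\neg\psi$ is true in $G_n$. If $\psi=\exists y\,\theta(y)$ is true, also add a true sentence $\theta(w)$, where $w$ is a word in $A$. There is a similar task for each sentence of $L_{A\cup\{s\}}$, with $G_n*\langle s\rangle$ and $\Psi_n$.

2) \emph{For a formula $\theta(X,Y)$.} Since $G_n$ is stable, for some $k$ there are no tuples $a_1,\dots,a_k,b_1,\dots,b_k$ such that $\theta(a_i,b_l)$ holds exactly when $i\le l$. Add the sentence that says this to $\Phi_n$.

3) \emph{For a word $w$.} If $w\ne1$ in $G_n$, add a generator of its centralizer to $C_n$.

4) \emph{For words $u,v,g$.} If $u$ and $v$ do not commute in $G_n$, use Theorem \ref{sc}.2 to find $w\in\langle u,v\rangle$ such that $g^{-1}w$ is admissible. Put $G_{n+1}=G_n/\ncl{g^{-1}w}$.

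5) \emph{Performed infinitely often.} Choose an admissible $r\ne1$. Either put $G_{n+1}=G_n/\ncl r$, or add the sentence $r\ne1$ to $\Phi_n$.

\smallskip
Let $H$ be the direct limit of the groups $G_n$. It is torsion-free and non-abelian. The direct limit of the groups $G_n*\langle s\rangle$ is $H*\langle s\rangle$.

By 1), the truth value of each sentence in $G_n$ is eventually constant. We claim that this value is its truth value in $H$. This is clear for atomic sentences, and it passes to Boolean combinations. If $\exists y\,\theta(y)$ is eventually true, then by 1) some $\theta(w)$ is eventually true, and by induction $H\models\theta(w)$. Conversely, every element of $H$ is represented by a word $w$. If $H\models\theta(w)$, then $\theta(w)$ is eventually true by induction, and so is $\exists y\,\theta(y)$. This proves the claim. The same argument applies to $H*\langle s\rangle$.

In particular, $H$ satisfies $\phi$, and by 2) its theory is stable. By Theorem \ref{basic}.3, the groups $G_n$ and $G_n*\langle s\rangle$ satisfy the same sentences of $L_A$. Hence so do $H$ and $H*\langle s\rangle$. Since $A$ generates $H$, this means that $H$ is an elementary subgroup of $H*\langle s\rangle$.

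Two elements that commute in $H$ already commute in some $G_n$. So by 3) the centralizers of non-trivial elements of $H$ are cyclic. By 4), any two non-commuting elements generate $H$. Therefore every proper subgroup of $H$ is cyclic. A proper non-trivial normal subgroup would be infinite cyclic, and its centralizer would be a cyclic subgroup of index at most two. This is impossible in a non-abelian torsion-free group. So $H$ is simple.

Different sequences of choices in 5) give different kernels of the map $G\to H$. There are only countably many homomorphisms from $G$ to a given countable group. So we obtain continuum many isomorphism types. Theorem \ref{monster} is proved.

\section{Appendix: test sequences and graded formal solutions}

We explain how parts 2) and 3) of Theorem \ref{test} are read from \cite{Sela2}.

The $k$-th term of a test sequence is constructed floor by floor, starting from a member of the family (see the proof of Theorem 1.3, Definition 1.20 and Lemma 1.21 in \cite{Sela2}). The values on each floor must be much longer than those on the floors below. This is achieved by taking large powers, and a power of any size costs one operation.

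On an abelian floor the new generators are sent to large powers of an element of the centralizer of the peg. The residues of these powers can be chosen freely.

On a free floor the generators are sent to long small cancellation words, for example to Merzlyakov words $a^{i+1}b\,a^{i+2}b\cdots a^{i+l}b$ in suitable fixed elements $a,b$. The number $l$ depends only on $k$ and on the rank of the floor. The number $i$ is chosen large in terms of the lower floors.

On a surface floor the retraction is composed with a product of powers of Dehn twists along the curves of two systems that fill the surface. The number of factors depends only on $k$ and on the systems. Only the powers depend on the lower floors. Composing with a power of one twist multiplies or conjugates the values of suitable generators by a power of the value of the curve. This takes boundedly many operations. The systems must be adapted to the retraction, so that the pieces cut out by the first system have non-abelian images. For given systems, the specializations for which this fails form a finite union of varieties. By the Noetherian property, finitely many choices of systems are enough for all non-degenerate specializations. This gives 2).

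For 3), the extensions of graded test sequences to solutions of $U=1$ factor, after passing to subsequences, through finitely many maximal graded formal limit groups. Each of these has a graded formal Makanin--Razborov diagram, whose resolutions end in free products of graded closures of $T$ with free groups (see \cite[Section 3]{Sela2}, in particular the construction leading to Theorem 3.7). The groups $T'$ are the completions of these resolutions.

\end{document}
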